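# Resonant monodromy and the Deligne–Simpson problem for arbitrary quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Crawley-Boevey's Monodromy Theorem identifies non-resonant connection systems on a compact Riemann surface quiver with modules over a localized multiplicative preprojective algebra. We extend it to an equivalence with no non-resonance hypothesis. We then solve the existence problem for the categories it identifies. For every quiver, all parameters and every algebraically closed field, we determine the dimension vectors of semistable and of stable modules, and we prove that every non-empty multiplicative quiver variety is irreducible.

## 1. Introduction

### 1.1 Setting

Write $\mathbf e(s)=e^{2\pi\sqrt{-1}s}$. A *Riemann surface quiver* $\Gamma$ is a Riemann surface $Y$ with finitely many components $Y_i$ ($i\in I$), together with finitely many arrows $a:y\to y'$ between its points. As in the Monodromy Theorem of [CB3], we assume that all endpoints are distinct. Let $D$ be the set of endpoints and fix $\lambda\in\mathbb C^D$.

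A *$\lambda$-connection system* consists of a vector bundle $E$ on $Y$, a connection $\nabla$ with logarithmic poles on $D$, and maps $E_a:E_y\to E_{y'}$, $\nabla_a:E_{y'}\to E_y$ such that
$$\operatorname{Res}_y\nabla-\lambda_y=\nabla_aE_a,\qquad \lambda_{y'}-\operatorname{Res}_{y'}\nabla=E_a\nabla_a .$$
These form a category $\mathcal C_{\Gamma,\lambda}$. The full subcategory in which all $E_a\nabla_a$ have eigenvalues in a set $T\ni0$ is $\mathcal C^T_{\Gamma,\lambda}$.

Let $Q$ be a finite quiver with vertex set $I$, loops allowed. Let $K$ be a field and $q\in(K^\times)^I$. A module over the *multiplicative preprojective algebra* $\Lambda^q$ is a representation of the double quiver in which all $1+aa^*$ and $1+a^*a$ are invertible and
$$\prod_{h(a)=i}(1+aa^*)\prod_{t(a)=i}(1+a^*a)^{-1}=q_i\qquad(i\in I).$$
Up to isomorphism the order of the factors is immaterial [CS, Theorem 1.4]. All modules are finite-dimensional.

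Let $\theta\in\mathbb R^I$. A module $X$ with $\theta\cdot\dim X=0$ is *$\theta$-semistable* (*$\theta$-stable*) if $\theta\cdot\dim M\le0$ (respectively $<0$) for all submodules $0\ne M\ne X$. For $\theta=0$, stable means simple. For $K$ algebraically closed, let $\mathcal X_\alpha\subset\operatorname{Rep}(\Lambda^q,\alpha)$ be the open set of semistable modules. Its quotient $\mathcal M_\alpha=\mathcal X_\alpha/\!\!/\mathrm{GL}_\alpha$ is the *multiplicative quiver variety*. The points of $\mathcal M_\alpha$ correspond to direct sums of stable modules [Ki].

Put
$$\tau(\alpha)=\sum_i\alpha_i^2-\sum_a\alpha_{t(a)}\alpha_{h(a)},\qquad p(\alpha)=1-\tau(\alpha),$$
and let $(\,,)$ be the symmetric form with $(\alpha,\alpha)=2\tau(\alpha)$. For a subgroup $L\subset\mathbb Z^I$ we use the following notation.

- $R_L^+$ is the set of positive roots in $L$.
- $P_L(\alpha)$ is the maximum of $\sum p(\beta_j)$ over all decompositions $\alpha=\sum\beta_j$ with $\beta_j\in R^+_L$.
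- $\Sigma_L$ is the set of $\alpha\in R_L^+$ with $p(\alpha)>\sum p(\beta_j)$ for every such decomposition into at least two parts.

Every element of $R_L^+$ is a sum of elements of $\Sigma_L$. Set $L(q,\theta)=\{\gamma:q^\gamma=1,\ \theta\cdot\gamma=0\}$.

### 1.2 The best previous results

**Monodromy.** Suppose that $T$ is *non-resonant*: no two distinct elements differ by an integer. Crawley-Boevey [CB3, Theorem 2] proved that $\mathcal C^T_{\Gamma,\lambda}$ is equivalent to a category of linked local systems. For compact $\Gamma$ these are $\Lambda^q$-modules. He deduced a positive answer to Hilbert's 21st problem for Dynkin quivers with $q=1$. Bezrukavnikov and Kapranov [BK] interpreted the target in terms of microlocal sheaves. Yamakawa [Ya] treated filtered local systems for star-shaped quivers.

**Existence.** Crawley-Boevey and Shaw [CS, Theorem 1.11] showed, in characteristic zero, that simple modules exist for $\alpha\in\Sigma_{L(q,0)}$ *provided* some module of dimension $\alpha$ exists. For star-shaped quivers over $\mathbb C$ they deduced the sufficiency half of the Deligne–Simpson problem. Schedler and Tirelli [ST] reduced necessity to some exceptional dimension vectors. Necessity for star-shaped quivers over $\mathbb C$ was proved by Crawley-Boevey and Hubery [CH] and by Shu [Sh1]; see also [DS].

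**Irreducibility.** Shu [Sh2] proved in November 2026 that tame complex character varieties are irreducible, building on [HLR] and [Sc]. These correspond to comet-shaped quivers. Framed cyclic quivers with generic parameters are treated in [BEF]. For general quivers even connectedness is posed as an open problem in [ST, §7], and again in [Sh2, §1.3].

### 1.3 New results

Fix a transversal $T\ni0$ to $\mathbb Z$ in $\mathbb C$, and a loop $\ell_y$ around each $y\in D$. Given representations $\rho_i:\pi_1(Y_i\setminus D)\to\mathrm{GL}(V_i)$ and $y\in D\cap Y_i$, put $V_y=V_i$ and $M_y=(\mathbf e(\lambda_y)\rho_i(\ell_y))^{\pm1}$. The exponent is $+1$ at heads and $-1$ at tails.

Let $\mathcal F_{\Gamma,\lambda}$ be the category of such representations equipped with:

- a finite $M_y$-stable $\mathbb Z$-filtration of each $V_y$, increasing at tails and decreasing at heads;
- for each $a:y\to y'$, graded maps $u:\operatorname{gr}V_y\to\operatorname{gr}V_{y'}$ and $v:\operatorname{gr}V_{y'}\to\operatorname{gr}V_y$, with $u$ invertible in every non-zero degree and
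$$1+vu=\operatorname{gr}M_y,\qquad1+uv=\operatorname{gr}M_{y'}.$$

Morphisms are filtered maps of representations whose associated graded maps commute with $u$ and $v$.

**Theorem A.** *Monodromy gives an equivalence $\mathcal C_{\Gamma,\lambda}\simeq\mathcal F_{\Gamma,\lambda}$. Under it, $\mathcal C^T_{\Gamma,\lambda}$ corresponds to the objects concentrated in degree $0$.*

Every non-resonant set lies in a transversal, so the degree $0$ case contains [CB3, Theorem 2]. Most of the work goes into the next result.

**Theorem B.** *Let $K$ be algebraically closed, of any characteristic. Let $Q,q,\theta$ be arbitrary, $L=L(q,\theta)$ and $0\ne\alpha\in\mathbb N^I$.*

1. *$\mathcal X_\alpha\neq\emptyset$ if and only if $\alpha$ is a sum of elements of $R^+_L$.*
2. *A $\theta$-stable module of dimension $\alpha$ exists if and only if $\alpha\in\Sigma_L$. In that case $\mathcal X_\alpha$ is irreducible of dimension $\alpha\cdot\alpha-1+2p(\alpha)$.*
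3. *If $\mathcal M_\alpha$ is non-empty, it is irreducible of dimension $2P_L(\alpha)$.*

**Corollary C.** *Let $\Gamma$ be compact. Let $Q$ be the quiver on $I$ induced by its arrows, with $\operatorname{genus}(Y_i)$ loops added at $i$. Put $q_i=\prod_{y\in D\cap Y_i}\mathbf e(\lambda_y)$ and $L=L(q,0)$.*

1. *$\mathcal C^T_{\Gamma,\lambda}$ has an object of rank vector $\alpha$ if and only if $\alpha$ is a sum of elements of $R^+_L$. It has a simple one if and only if $\alpha\in\Sigma_L$.*
2. *(Generic Hilbert 21st problem.) Suppose all $Y_i\cong\mathbb P^1$, $\lambda=0$ and $\alpha\in\Sigma_L$. Then the monodromies of non-resonant systems on trivial bundles are dense in $\operatorname{Rep}(\Lambda^1,\alpha)$ in the classical topology. Here the non-resonant set may depend on the system and on the arrow.*

### 1.4 Results used

We use Lemma 1.5 and Theorems 1.6, 1.7 and 1.10 of [CS]. The first three hold over any field.

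- **(CS1)** $q^{\dim X}=1$ for every module $X$.
- **(CS2)** $\dim\operatorname{Ext}^1(M,N)=\dim\operatorname{Hom}(M,N)+\dim\operatorname{Hom}(N,M)-(\dim M,\dim N)$.
- **(CS3)** If $i$ is loop-free and $q_i\ne1$, there is an equivalence from $\Lambda^q$-modules to $\Lambda^{q'}$-modules acting on dimension vectors as the reflection $s_i$. Here $q'^{\gamma}=q^{s_i\gamma}$.
- **(CS4)** Over an algebraically closed field, every component of $\operatorname{Rep}(\Lambda^q,\alpha)$ has dimension at least $\alpha\cdot\alpha-1+2p(\alpha)$. The open set where $\operatorname{End}=K$ is empty or smooth of that dimension.

We also use the Lang–Weil estimates, the character theory of $\mathrm{GL}_n$ over finite fields (recalled in §4), and standard facts on roots [Ka]. These include Kac's theorem that the positive roots are the dimension vectors of indecomposable complex representations of $Q$.

## 2. Proof of Theorem A

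The local ingredient is Levelt's filtration [Le].

**Lemma 2.1.** *Let $T'$ be a transversal to $\mathbb Z$ in $\mathbb C$. Logarithmic connections $(E,\nabla)$ on a disc with a pole at $0$ are equivalent to triples $(V,M,F)$, where $M\in\mathrm{GL}(V)$ is the monodromy and $F$ is a finite increasing $M$-stable filtration. There is a natural isomorphism $E_0\cong\operatorname{gr}V$. Under it the residue is graded, has eigenvalues in $T'+n$ in degree $n$, and satisfies $\mathbf e(-\operatorname{Res}\nabla)=\operatorname{gr}M$.*

*Proof.* Let $\zeta$ be the coordinate. Write $M=\mathbf e(-R)$, where $R$ has eigenvalues in $T'$. Logarithmic singularities are regular, so $E[\zeta^{-1}]$ is naturally $(\mathcal O[\zeta^{-1}]\otimes V,\ d+R\,d\zeta/\zeta)$. The possible $E$ are the lattices stable under $\zeta\partial_\zeta+R$.

A lattice lies between $\zeta^N\mathcal O\otimes V$ and $\zeta^{-N}\mathcal O\otimes V$ for some $N$. The operator acts on $\zeta^nV$ with eigenvalues in $T'+n$, and these sets are disjoint. So the stable lattices are exactly the sums $\sum_n\zeta^n\mathcal O\otimes F_n$ with $F$ as stated. A flat map preserves lattices exactly when it preserves filtrations. Finally $E/\zeta E=\bigoplus_n\zeta^nF_n/F_{n-1}$, with residue $R+n$ in degree $n$. ∎

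For an arrow $a:y\to y'$, apply the lemma with $T'=\lambda_y+T$ at $y$ and with $T'=\lambda_{y'}-T$ at $y'$. Reverse the indexing at $y'$. Then
$$A=\operatorname{Res}_y\nabla-\lambda_y,\qquad B=\lambda_{y'}-\operatorname{Res}_{y'}\nabla$$
have eigenvalues in $T+n$ in degree $n$. Also $\mathbf e(A)=\operatorname{gr}M_y$ and $\mathbf e(B)=\operatorname{gr}M_{y'}$. By the usual correspondence on $Y\setminus D$, it remains only to match the linking data.

Suppose $\nabla_aE_a=A$ and $E_a\nabla_a=B$. Both maps intertwine $A$ and $B$, so they are graded. They are invertible in degree $n\ne0$, since $0\notin T+n$. Let $g$ be the entire function $(\mathbf e(s)-1)/s$. Then $u=E_a$ and $v=\nabla_a\,g(B)$ satisfy the conditions defining $\mathcal F_{\Gamma,\lambda}$.

Conversely, any such $u,v$ intertwine $\mathbf e(A)$ and $\mathbf e(B)$. In each degree, $A$ and $B$ are the same polynomial in their exponentials, so $u,v$ intertwine $A$ and $B$. In degree $0$ the maps $g(A)$ and $g(B)$ are invertible, and we put $\nabla_a=v\,g(B)^{-1}$. In other degrees we put $\nabla_a=u^{-1}B$. With $E_a=u$, this inverts the previous construction.

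Both constructions respect morphisms. The eigenvalues lie in $T$ exactly when only degree $0$ occurs. ∎

The proof allows $T$ to depend on the arrow.

The filtrations cannot be dropped. On two discs, take $M_y=-1$ on $\mathbb C^2$, and let $M_{y'}$ be a Jordan block of size $2$ with eigenvalue $-1$. With one-dimensional pieces in degrees $0$ and $1$, these data extend to an object of $\mathcal F_{\Gamma,\lambda}$. But no maps between the unfiltered spaces satisfy $1+vu=M_y$ and $1+uv=M_{y'}$, since $vu=-2$ forces $uv=-2$.

## 3. Lemmas on roots

Let $\epsilon_i$ be the coordinate vectors, and order $\mathbb Z^I$ componentwise. The *fundamental region* $F$ consists of the $\alpha>0$ with connected support and $(\alpha,\epsilon_i)\le0$ for all $i$.

If $\alpha\in F$ and $\tau(\alpha)=0$, then its support is extended Dynkin (possibly a single loop), and $\alpha$ is a multiple of the minimal imaginary root $\delta$. On such a quiver $\tau\geq0$, with zero set the radical $\mathbb Z\delta$. Each real root is congruent modulo $\delta$ to one with $0<\rho<\delta$.

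**Lemma 3.1** (Kac). *Let $\alpha\in F$ with $\tau(\alpha)<0$, and put $f(\beta)=-(\beta,\alpha-\beta)$. Then $f(\beta)\ge1$ for $0<\beta<\alpha$. Hence, if $\alpha=\sum\beta_j$ with at least two parts $\beta_j>0$, then*
$$\sum\tau(\beta_j)-\tau(\alpha)=\tfrac12\sum f(\beta_j)>0.$$

*Proof.* Work on the support of $\alpha$. Put $c_i=-(\alpha,\epsilon_i)\ge0$ and $r_i=\beta_i/\alpha_i$. Expanding gives
$$f(\beta)=c\cdot\beta+(\beta,\beta)=\sum_ic_i\alpha_ir_i(1-r_i)+\sum_a\alpha_{t(a)}\alpha_{h(a)}(r_{t(a)}-r_{h(a)})^2 .$$
If this vanishes, then $r$ is a constant in $(0,1)$ and $c=0$. That contradicts $\tau(\alpha)<0$. ∎

**Lemma 3.2.** *On an extended Dynkin quiver, let $L\ni\delta$ be a subgroup. Suppose $\eta$ is congruent modulo $\delta$ to a sum of real roots in $L$. If $(\eta,\rho)\le1$ for all real roots $\rho\in L$ with $0<\rho<\delta$, then $\eta\in\mathbb Z\delta$.*

*Proof.* The inequality holds for all real roots in $L$. Take a shortest expression $\eta\equiv\rho_1+\dots+\rho_r$. Then $(\rho_1,\rho_j)\ge0$ for $j>1$, since otherwise $\rho_1+\rho_j$ is a real root or lies in $\mathbb Z\delta$. So $r>0$ would give $(\eta,\rho_1)\ge2$. ∎

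**Lemma 3.3.** *Let $\rho$ be a positive root supported in $J\sqcup J'$. Suppose exactly one arrow joins $J$ and $J'$, and its end $j\in J$ has $\rho_j=1$. Then $\rho|_J$ is a root.*

*Proof.* An indecomposable representation of dimension $\rho$ has indecomposable restriction to $J$, because a summand vanishing at $j$ would be a summand of the whole. Apply Kac's theorem. ∎

The next lemma is a version of the classifications in [CB1, §8] and [ST, §6]. We give a short direct proof.

**Lemma 3.4.** *Let $\alpha\in F\cap L$ with $\tau(\alpha)<0$ and $\alpha\notin\Sigma_L$. Then $\alpha=\beta+m\gamma$ with $\beta,\gamma\in R_L^+$, where:*

- *the supports $J$ of $\beta$ and $J'$ of $\gamma$ are disjoint and joined by exactly one arrow;*
- *the ends $j\in J$ and $k\in J'$ of this arrow satisfy $\beta_j=\gamma_k=1$;*
- *either $m=1$, or $m\ge2$ and $J'$ is extended Dynkin with $\gamma=\delta$.*

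*In particular $(\beta,\gamma)=-1$ and $p(\alpha)=p(\beta)+m\,p(\gamma)$.*

*Proof.* Restrict to the support of $\alpha$, and keep the notation $f,c$. Some decomposition into $r\ge2$ elements of $R_L^+$ has $\sum p(\beta_l)\ge p(\alpha)$. This says $\sum f(\beta_l)\le2r-2$. So $\alpha=\beta'+\beta''$ with $\beta',\beta''>0$ in $L$ and $(\beta',\beta'')=-1$.

Let $\eta$ be the componentwise minimum of $\beta'$ and $\beta''$. Then
$$1=f(\eta)-(\beta'-\eta,\beta''-\eta),$$
and $\beta'-\eta$, $\beta''-\eta$ have disjoint supports. If $\eta=0$, we get the stated configuration with $m=1$.

Suppose $\eta\ne0$. Then $f(\eta)=1$, and no arrow joins the supports of $\beta'-\eta$ and $\beta''-\eta$. Since $2\eta\le\alpha$,
$$0\le f(2\eta)=2+2(\eta,\eta).$$
Also $(\eta,\eta)=1-c\cdot\eta\le1$, and $(\eta,\eta)$ is even. Hence $(\eta,\eta)=0$ and $c\cdot\eta=1$. For $i$ in the support of $\eta$,
$$1\le f(2\eta-\epsilon_i)\le4-4(\eta,\epsilon_i).$$
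So $(\eta,\epsilon_i)\le0$, and equality holds because $(\eta,\eta)=0$.

Each component of the support of $\eta$ is therefore extended Dynkin, and $\eta$ restricts to a multiple of its $\delta$. Each such $\delta$ has $c\cdot\delta=f(\delta)\ge1$. So there is just one component $J'$, and $\eta=\delta$.

Let $J$ be the complement of $J'$. The equation $(\alpha,\delta)=-1$ says that exactly one arrow joins $J$ and $J'$, with ends satisfying $\alpha_j=\delta_k=1$. For $0<\rho<\delta$ we have $(\alpha|_{J'},\rho)=\rho_k-c\cdot\rho\le1$. Lemma 3.2, applied to the whole lattice of $J'$, gives $\alpha|_{J'}=m\delta$. Here $m\ge2$.

The support of $\alpha-2\delta$ is $J$ or $J\cup J'$, so it is connected. Hence one of $\beta'-\delta$ and $\beta''-\delta$ vanishes. Thus $\delta\in L$, and so $\alpha|_J\in L$.

In both cases $\beta$ and $\gamma$ are roots, by Lemma 3.3. ∎

## 4. Counting modules

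In this section $q$ is defined over a finite field $\mathbb F$ with $z$ elements, and $L=L(q,\theta)$. Give each module the *weight*
$$w(X)=z^{\tau(\dim X)}/|\operatorname{Aut}X|.$$
The total weight of the isomorphism classes of semistable modules of dimension $\alpha$ is
$$Z_\alpha(z)=z^{\tau(\alpha)}\,|\mathcal X_\alpha(\mathbb F)|\,/\,|\mathrm{GL}_\alpha(\mathbb F)|.$$
Riedtmann's formula for Hall numbers, combined with (CS2), reads
$$w(X)\cdot\#\{M'\subset X:M'\cong M,\ X/M'\cong N\}=w(M)\,w(N)\,|\operatorname{Hom}(M,N)|\;\varpi_X.\tag{1}$$
Here $\varpi_X$ is the proportion of classes in $\operatorname{Ext}^1(N,M)$ with middle term $X$.

For partitions $\nu\subset\kappa$, let $S_{\kappa/\nu}=s_{\kappa/\nu}(z^{-1},z^{-2},\dots)$. This specialized skew Schur function is rational in $z$. Define
$$W_{\kappa\pi}=\sum_{\nu\subset\kappa\cap\pi}z^{-|\nu|}\frac{S_{\kappa/\nu}S_{\pi/\nu}}{S_\kappa S_\pi},\qquad
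\Omega(z,x)=\sum_{(\kappa^i)_{i\in I}}\ \prod_i(zx_i)^{|\kappa^i|}S_{\kappa^i}^2\prod_aW_{\kappa^{t(a)}\kappa^{h(a)}}.$$
Write $\log\Omega=\sum_{\beta>0} B_\beta(z)x^\beta$. With $\mu$ the Möbius function, put
$$C_\gamma(z)=(z-1)\sum_{k\mid\gamma}\frac{\mu(k)}kB_{\gamma/k}(z^k).$$
These rational functions depend only on $Q$.

**Proposition 4.1.**
$$\sum_\alpha Z_\alpha(z)\,x^\alpha=\exp\Big(\sum_{0<\gamma\in L}\ \sum_{e\ge1}\frac1e\,C_\gamma(z^e)\,x^{e\gamma}\Big).$$

The method follows [HLR], and Scognamiglio [Sc] proved a formula of this shape for character stacks. The computation (2) for a single arrow is what makes arbitrary quivers accessible.

*Proof.* We recall the characters of $G_n=\mathrm{GL}_n(\mathbb F)$ [Ma, Chapter IV]. Let $\Theta_d$ be the set of Frobenius orbits of size $d$ of characters of $\mathbb F_{z^d}^\times$. For $\varphi\in\Theta_d$, put $d(\varphi)=d$ and choose $\xi_\varphi\in\varphi$.

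- The irreducible characters $\chi_{\boldsymbol\kappa}$ are indexed by partition-valued functions on $\bigsqcup\Theta_d$ with $\sum d(\varphi)|\boldsymbol\kappa(\varphi)|=n$.
- Parabolic induction corresponds to multiplication of the functions $\prod_\varphi s_{\boldsymbol\kappa(\varphi)}$. So parabolic restriction sends $\chi_{\boldsymbol\kappa}$ to $\sum_{\boldsymbol\nu}\chi_{\boldsymbol\nu}\boxtimes\chi_{\boldsymbol\kappa/\boldsymbol\nu}$.
- $\chi_{\boldsymbol\kappa}(1)/|G_n|=z^{-\binom n2}\prod_\varphi S_{\boldsymbol\kappa(\varphi)}(z^{d(\varphi)})$. By linearity this also holds for skew shapes.
- A scalar $c\in\mathbb F^\times$ acts by $\omega_{\boldsymbol\kappa}(c)=\prod_\varphi\xi_\varphi(c)^{|\boldsymbol\kappa(\varphi)|}$.

*One arrow.* For characters of $G_m$ and $G_n$, consider
$$H=\sum_{a,b}\overline{\chi_{\boldsymbol\kappa}(1+ba)}\,\chi_{\boldsymbol\pi}(1+ab).$$
The sum is over $a:\mathbb F^m\to\mathbb F^n$ and $b:\mathbb F^n\to\mathbb F^m$ with $1+ab$ invertible. The number of $a$ of rank $r$ is
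$$\frac{|G_m||G_n|}{|G_r||G_{m-r}||G_{n-r}|\,z^{r(m-r)+r(n-r)}}.$$
For $a=\left(\begin{smallmatrix}1_r&0\\0&0\end{smallmatrix}\right)$ we have
$$1+ba=\begin{pmatrix}1+b_{11}&0\\b_{21}&1\end{pmatrix},\qquad1+ab=\begin{pmatrix}1+b_{11}&b_{12}\\0&1\end{pmatrix}.$$
Averaging over $b_{21}$ and $b_{12}$ performs parabolic restriction. The block $b_{22}$ is free, and $1+b_{11}$ runs over $G_r$. Orthogonality on $G_r$ gives
$$\frac H{|G_m||G_n|}=\sum_rz^{(m-r)(n-r)}\sum_{\chi_{\boldsymbol\nu}\in\operatorname{Irr}G_r}\frac{\chi_{\boldsymbol\kappa/\boldsymbol\nu}(1)}{|G_{m-r}|}\,\frac{\chi_{\boldsymbol\pi/\boldsymbol\nu}(1)}{|G_{n-r}|}.$$
Now $(m-r)(n-r)-\binom{m-r}2-\binom{n-r}2+\binom m2+\binom n2=mn-r$. The degree formula therefore yields
$$\frac H{\chi_{\boldsymbol\kappa}(1)\chi_{\boldsymbol\pi}(1)}=z^{mn}\prod_\varphi W_{\boldsymbol\kappa(\varphi)\boldsymbol\pi(\varphi)}(z^{d(\varphi)}).\tag{2}$$

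*The case $\theta=0$.* Detect the defining relation with the function $|G|^{-1}\sum_\chi\chi(1)\chi$ on $G=\mathrm{GL}_\alpha(\mathbb F)$. The number of pairs $(a,b)$ with given $(1+ba,1+ab)$ is invariant under conjugating the two entries independently. This is true also for a loop. By Schur's lemma, each factor $g$ of the relation at $i$ may thus be replaced by the scalar $\chi_i(g)/\chi_i(1)$. We obtain
$$\frac{|\mathcal X_\alpha(\mathbb F)|}{|G|}=\sum_{(\chi_i)}\ \prod_i\frac{\chi_i(1)^2}{|G_{\alpha_i}|^2}\,\omega_i(q_i)^{-1}\prod_a\frac{H(\chi_{t(a)},\chi_{h(a)})}{\chi_{t(a)}(1)\chi_{h(a)}(1)}.$$
By (2) and the degree formula,
$$\sum_\alpha Z_\alpha x^\alpha=\prod_\varphi\Omega\Big(z^{d(\varphi)},\big(\xi_\varphi(q_i)^{-1}x_i^{d(\varphi)}\big)_i\Big).$$

For $d=ek$, the characters of $\mathbb F_{z^d}^\times$ fixed by the $e$th power of Frobenius are those factoring through the norm to $\mathbb F_{z^e}$. This norm sends $c\in\mathbb F^\times$ to $c^k$. Möbius inversion gives
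$$\sum_{\varphi\in\Theta_d}\xi_\varphi(c)=\frac1d\sum_{ek=d,\ c^k=1}\mu(k)(z^e-1).$$
Take the logarithm of the product over $\varphi$, apply this with $c=q^{-\beta}$, and put $\gamma=k\beta$. This gives the formula.

*General $\theta$.* Use Harder–Narasimhan filtrations for the slope $\theta\cdot\alpha/\sum\alpha_i$, as in [Re]. There are no non-zero maps from higher to lower slope. By (1), the series for all modules is the product, over all slopes, of the series of semistable modules of that slope. Take logarithms and keep the terms of slope zero. ∎

Write $f\sim g$ if $f/g=1+O(1/z)$ as $z\to\infty$.

**Proposition 4.2.** *If $\alpha>0$ is a root, then $C_\alpha\sim z^{p(\alpha)}$. Otherwise $C_\alpha=0$.*

*Proof.* Take $\theta=0$. If $q^\alpha=1$ and $q^\gamma\ne1$ for $0<\gamma<\alpha$, then $Z_\alpha=C_\alpha$.

Given a finite subset of $\mathbb Z^I\setminus\mathbb Z\alpha$, there are infinitely many $z$ admitting a $q$ with $q^\alpha=1$ and $q^\gamma\ne1$ on that subset. Indeed, write $\alpha=m\alpha_0$ with $\alpha_0$ part of a basis. Take $z\equiv1\pmod m$ large, send $\alpha_0$ to a primitive $m$th root of unity, and choose the other values generally.

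Let $i$ be loop-free and $\alpha\ne\epsilon_i$. We can choose $q$ with $q_i\ne1$ so that both $q$ and $q'$ are generic in this sense, for $\alpha$ and $s_i\alpha$ respectively. Then (CS3) gives $C_\alpha=C_{s_i\alpha}$ if $s_i\alpha>0$, and $C_\alpha=0$ otherwise. By (CS1), $C_\alpha=0$ if $\alpha$ has disconnected support. Also $C_{\epsilon_i}=z/(z-1)$. By induction on height, it remains to treat $\alpha\in F$.

Write $\kappa'$ for the sequence of column lengths of $\kappa$. Filling each column with $1,2,\dots$ gives the unique semistandard tableau of shape $\kappa/\nu$ with least sum. Hence
$$S_{\kappa/\nu}\sim z^{-(\|\kappa'-\nu'\|^2+|\kappa|-|\nu|)/2}.$$
The term $\nu=\kappa\cap\pi$ therefore strictly dominates in $W_{\kappa\pi}$, and $W_{\kappa\pi}\sim z^{\kappa'\cdot\pi'}$. So the term of $\Omega$ indexed by $(\kappa^i)$ is
$$\sim z^{-\sum_j\tau(\beta_j)}x^{\sum_j\beta_j},\qquad\text{where }\beta_j=\big((\kappa^i)'_j\big)_{i\in I}.\tag{3}$$

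Now $C_\alpha/(z-1)$ is the coefficient of $x^\alpha$ in $\sum_k\frac{\mu(k)}k\log\Omega(z^k,x^k)$. By (3), it is a rational linear combination of terms $\sim z^{-\sum\tau(\beta_j)}$ with $\sum\beta_j=\alpha$. The one-part decomposition occurs once, with coefficient $1$. If $\tau(\alpha)<0$, it dominates by Lemma 3.1, and $C_\alpha\sim z^{1-\tau(\alpha)}$.

If $\tau(\alpha)=0$, restrict to the extended Dynkin support. By (3), as $z\to\infty$,
$$\Omega\longrightarrow\sum_\kappa x^{|\kappa|\delta}=\prod_{n\ge1}(1-x^{n\delta})^{-1}.$$
So $C_\alpha/(z-1)\to1$. ∎

Fix $q$ and let $\mathbb F$ run through the finite extensions of a field of definition. The two propositions give
$$Z_\alpha=0\ \text{ if }\alpha\notin\mathbb NR^+_L,\qquad Z_\alpha\sim c_\alpha z^{P_L(\alpha)}\ \text{ otherwise},\tag{4}$$
where $c_\alpha>0$, and $c_\alpha=1$ if $\alpha\in\Sigma_L$.

## 5. Existence of stable modules

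**Reduction to finite fields.** Fix $\alpha$. Let $A\subset K$ be the ring generated by the $q_i^{\pm1}$ and the inverses of the non-zero elements $q^\gamma-1$ with $0<\gamma\le\alpha$. The semistable and stable loci are schemes of finite type over $A$. Non-emptiness, dimension and irreducibility of their geometric fibres are constant on a dense open subset of $\operatorname{Spec}A$. This subset contains a closed point, whose residue field is finite. Specializing there does not change $\{\gamma\in L:0<\gamma\le\alpha\}$.

So in proving B(1) and B(2) we may assume that $K$ is the algebraic closure of a finite field.

Part (1) now follows from (4). For $\alpha\in\Sigma_L$, (4) and Lang–Weil show that $\mathcal X_\alpha$ has dimension $\alpha\cdot\alpha-1+2p(\alpha)$, with exactly one component of that dimension. By (CS4) it is irreducible.

Let $\mathcal A$ be the abelian category of semistable modules over $\mathbb F$. By Galois descent, its simple objects $S$ with $|\operatorname{End}S|=z^d$ correspond to Galois orbits of size $d$ of absolutely stable modules over $\mathbb F_{z^d}$. The correspondence is restriction of scalars. Let $v_k(S)$ be the total weight of the objects of length $k$ whose composition factors are all $S$.

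**Lemma 5.1.** $v_k(S)\le8^kw(S)$.

*Proof.* Put $e=d-\tau(\dim S)=\frac12\dim\operatorname{Ext}^1(S,S)\ge0$. Then $w(S)\ge z^{-e}$. Since $\prod_{i\ge1}(1-2^{-i})>1/4$, we also have $w(S^n)\le4z^{-en^2}$.

If $e=0$, the only object is $S^k$, and we are done. If $e>0$, then $\tau(\dim S)<d$. As $d^2$ divides $\tau(\dim S)$, this forces $e\ge d$.

By (1), the objects with socle layers $S^{n_1},\dots,S^{n_s}$ have total weight at most
$$4^s\,z^{\,d\sum n_jn_{j+1}-e\sum n_j^2}\le4^kz^{-e}.$$
There are fewer than $2^k$ sequences $(n_j)$. ∎

**Proposition 5.2.** *If $\alpha\in\Sigma_L$, the absolutely stable modules of dimension $\alpha$ have total weight $\sim z^{p(\alpha)}$. In particular they exist.*

*Proof.* By (4), it suffices to show that the other objects have total weight $O(z^{p(\alpha)-1})$. There are three kinds.

*Objects $X$ with two non-isomorphic composition factors.* Choose a simple subobject $S$. Let $M$ be the largest subobject whose composition factors are all $S$. Then $0\ne M\ne X$ and $\operatorname{Hom}(M,X/M)=0$. By (1), the total weight is at most $\sum_{0<\beta<\alpha}Z_\beta Z_{\alpha-\beta}$.

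*Objects of length $k\ge2$ with all composition factors isomorphic.* By Lemma 5.1, the total weight is at most $8^kZ_{\alpha/k}$.

*Simple objects with $d\ge2$.* Here $\tau(\alpha)\le d$ and $d^2\mid\tau(\alpha)$, so $\tau(\alpha)\le0$. The weight of such an object is therefore at most that of the corresponding module over $\mathbb F_{z^d}$. The total weight is at most $Z_{\alpha/d}(z^d)$.

All three bounds are $O(z^{p(\alpha)-1})$, by (4) and the definition of $\Sigma_L$. ∎

## 6. Non-existence of stable modules

We finish the proof of B(2). Suppose that $X$ is $\theta$-stable of dimension $\alpha\notin\Sigma_L$. We use two operations.

*Perturbation.* Let $U\ni\alpha$ be a rational subspace spanned by elements of $L$. Replace $\theta$ by a nearby real vector whose kernel on $\mathbb Q^I$ is exactly $U$. Then $X$ remains stable, and $L$ becomes $L\cap U$.

*Reflection.* Suppose $i$ is loop-free and $\epsilon_i\notin L$. For every subgroup $L'\subset L$, the reflection $s_i$ gives bijections $R^+_{L'}\to R^+_{s_iL'}$ and $\Sigma_{L'}\to\Sigma_{s_iL'}$. We apply this only to vectors, not to modules.

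Proposition 5.2 and (CS2) give $(\alpha,\beta)\le0$ for all $\beta\in\Sigma_L$. So if $(\alpha,\epsilon_i)>0$, then $\epsilon_i\notin L$ and we may reflect. This lowers the height. It preserves the inequalities just stated, and it preserves the property of being a sum of elements of $R_L^+$, which holds by B(1).

We thus reach a product $s$ of such reflections with $s\alpha>0$ and $(s\alpha,\epsilon_i)\le0$ for all $i$. Applying B(1) after perturbation with $U=\mathbb Q\alpha$ shows that $\alpha$ is proportional to a root. So $s\alpha$ has connected support, and $s\alpha\in F$. We return to the original $\theta$ and distinguish two cases.

### The case $\tau(\alpha)<0$

As in [Sh1], we show that non-stable modules already fill a component.

Apply Lemma 3.4 to $s\alpha$ and $sL$, and transport the result back to get $\alpha=\beta+m\gamma$. Perturb with $U=\mathbb Q\beta+\mathbb Q\gamma$. The vectors $s\beta$ and $s\gamma$ have disjoint supports, and each has a coordinate equal to $1$. So now $R^+_L\subset\mathbb N\beta+\mathbb N\gamma$, whence $\beta,\gamma\in\Sigma_L$. Also $\alpha$ is indivisible.

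Choose $\theta'$ very near $\theta$, with rational kernel $\mathbb Q\alpha$ and with $\theta'\cdot\gamma<0$. Then $\alpha\in\Sigma_{L(q,\theta')}$, so the $\theta'$-semistable locus is irreducible. It contains $X$. Hence its points that are not $\theta$-stable form a proper closed subset, of total weight $O(z^{p(\alpha)-1})$.

Take absolutely $\theta$-stable modules $N$ of dimension $\beta$ and $S_1,\dots,S_m$ of dimension $\gamma$, with the $S_l$ pairwise non-isomorphic. By (CS2), $\dim\operatorname{Ext}^1(N,S_l)=1$. Consider an extension
$$0\to M=\textstyle\bigoplus S_l\to X'\to N\to0$$
whose $m$ components are all non-zero.

A subobject of $X'$ in $\mathcal A$ that surjects onto $N$ contains every $S_l$, since otherwise the $l$th component would split. So every proper subobject lies in $M$. A proper non-zero submodule of $X'$ therefore either has negative $\theta$-value or has dimension in $\mathbb N\gamma$. Thus $X'$ is $\theta'$-stable but not $\theta$-stable, and it determines $M$ and $N$.

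We have $w(M)=\prod w(S_l)$, since $m=1$ or $\tau(\gamma)=0$. If $m\ge2$, there are $\sim z^2$ choices for each $S_l$, all of equal weight. By (1) and Proposition 5.2, the modules $X'$ have total weight
$$(1-z^{-1})^m\sum_{M,N}w(M)w(N)\sim\frac{z^{p(\beta)+mp(\gamma)}}{m!}=\frac{z^{p(\alpha)}}{m!}.$$
This is a contradiction.

### The case $\tau(\alpha)=0$

Write $L\cap\mathbb Q\alpha=\mathbb Z\sigma$ and $\alpha=m\sigma$ with $m\geq1$. All $n\sigma$ with $n\ge1$ are roots with $p=1$. If $m=1$, every proper decomposition of $s\alpha$ in $R^+_{sL}$ consists of real roots, so $\alpha\in\Sigma_L$. Hence $m\ge2$. Perturb so that $L=\mathbb Z\sigma$.

Let $\mathcal S_n(z)$ be the set of isomorphism classes of absolutely stable modules of dimension $n\sigma$ over $\mathbb F_z$. Each has weight $1/(z-1)$. By (CS4) and Lang–Weil, $|\mathcal S_n(z)|=O(z^2)$. Since $X$ exists, $|\mathcal S_m(z)|$ is not $O(z)$. We shall contradict this.

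By (CS2), non-isomorphic simple objects of $\mathcal A$ have no extensions. So
$$\sum_nZ_{n\sigma}x^{n\sigma}=\prod_{S\text{ simple}}\Big(1+\sum_{k\ge1}v_k(S)\,x^{k\dim S}\Big).\tag{5}$$
Distinct Galois conjugates have no extensions either. Restriction of scalars therefore identifies the extension closure of a simple $S$ with that of the corresponding absolutely stable module over $\mathbb F_{z^d}$. In particular the two have the same numbers $v_k$.

Write $\log(1+\sum v_k(S)u^k)=\sum\ell_k(S)u^k$, and put
$$A_n(z)=\sum_{kl=n}\ \sum_{S\in\mathcal S_l(z)}\ell_k(S).$$
For $S\in\mathcal S_l(z)$, Lemma 5.1 gives $v_k(S)=O(z^{-1})$ and $\ell_k(S)=v_k(S)+O(z^{-2})$, uniformly in $S$. The elements of $\mathcal S_l(z^d)$ with fewer than $d$ conjugates descend to a proper subfield. There are $O(z^d)$ of them, so their contribution to $A_n(z^d)$ is $O(1)$.

Comparing the logarithm of (5) with Proposition 4.1 now gives
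$$\sum_{d\mid n}\frac1dA_{n/d}(z^d)=\sum_{d\mid n}\frac1dC_{n\sigma/d}(z^d)+O(1).$$
By induction on $n$, $A_n(z)=C_{n\sigma}(z)+O(1)=z+O(1)$. Hence
$$\sum_{kl=n}\ \sum_{S\in\mathcal S_l(z)}v_k(S)=z+O(1).\tag{6}$$
Taking $n=1$ gives $|\mathcal S_1(z)|=z^2+O(z)$.

We claim that $v_k(S)\ge1/(z-1)$ for $S\in\mathcal S_1(z)$. Let $u_k$ be the total weight of the uniserial objects of length $k$ with all factors $S$, and let $N$ be one of them. Both $\operatorname{Hom}(S,N)$ and $\operatorname{Hom}(N,S)$ are one-dimensional, so $\dim\operatorname{Ext}^1(N,S)=2$.

An extension of $N$ by the subobject $S$ is uniserial exactly when its class has non-zero image under the restriction map
$$\operatorname{Ext}^1(N,S)\to\operatorname{Ext}^1(\operatorname{soc}N,S).$$
This map is non-zero. That is clear for $k=1$. For $k\ge2$ its kernel is $\operatorname{Ext}^1(N/S,S)/\operatorname{Hom}(S,S)$, which has dimension $1$. So (1) gives
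$$u_{k+1}\ge(1-z^{-1})\,\frac z{z-1}\,u_k=u_k.$$
Since $u_1=1/(z-1)$, the claim follows.

In (6) with $n=m$, the terms with $l=1$ thus already contribute at least $z+O(1)$. All terms are non-negative, so those with $l=m$ contribute $O(1)$. This means $|\mathcal S_m(z)|=O(z)$, the required contradiction. Theorem B(2) is proved. ∎

## 7. Irreducibility

Let $K$ again be any algebraically closed field, and $L=L(q,\theta)$. By B(2) and (CS2),
$$(\rho,\rho')\le0\quad\text{for distinct }\rho,\rho'\in\Sigma_L.\tag{7}$$
In this section a *decomposition* has all its parts in $\Sigma_L$. The following canonical decomposition goes back to [CB2] in the additive case; compare [ST, §6].

**Lemma 7.1.** *Every non-zero $\alpha\in\mathbb NR_L^+$ has a decomposition of which every other decomposition is a refinement.*

*Proof.* We use induction on height, for all $(q,\theta)$ at once. We may assume $\alpha\notin\Sigma_L$. It suffices to write $\alpha$ as a sum of two non-zero vectors in such a way that every decomposition refines this sum.

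Suppose $(\alpha,\epsilon_i)>0$. If $\epsilon_i\notin L$, reflect and use induction. If $\epsilon_i\in L$, then $\epsilon_i$ occurs in every decomposition, by (7). If the support of $\alpha$ is disconnected, split off a component. So we may assume $\alpha\in F$.

*Suppose $\tau(\alpha)=0$.* As in §6, $\alpha=m\sigma$ with $m\ge2$, where $L\cap\mathbb Z\delta=\mathbb Z\sigma$. We show that each decomposition $\alpha=\sum b_\rho\rho$ has a partial sum equal to $\sigma$.

Choose a part $\rho_0$. If it is imaginary, it equals $\sigma$. Otherwise $\sigma-\rho_0$ is a real root in $L$. It is positive, since otherwise $\rho_0=\sigma+(\rho_0-\sigma)$ would not lie in $\Sigma_L$. So there is a decomposition $\sigma=\sum b'_\rho\rho$ with $b'_{\rho_0}>0$.

Put $\eta_\pm=\sum\max(\pm(b'_\rho-b_\rho),0)\,\rho$. Then $\eta_+-\eta_-\in\mathbb Z\delta$. By (7),
$$(\eta_+,\eta_+)=(\eta_+,\eta_-)\le0.$$
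Thus $\eta_+\in\mathbb Z\sigma$. As $0\le\eta_+<\sigma$, we get $\eta_+=0$. So $b'\le b$, as required.

*Suppose $\tau(\alpha)<0$.* Write $\alpha=\beta+m\gamma$ as in Lemma 3.4. In any decomposition, exactly one part $\rho$ has $\rho_j=1$. Every other part is supported in $J$ or in $J'$. Hence $\rho|_J$ and $\eta=\rho|_{J'}$ lie in $L$, and $\rho|_J$ is a root by Lemma 3.3. It suffices to prove $\eta=0$. Assume $\eta\neq0$.

If $m=1$, then $\rho_k=1$ by connectedness, and $\eta$ is a root by Lemma 3.3. But $p(\rho)=p(\rho|_J)+p(\eta)$, contradicting $\rho\in\Sigma_L$.

If $m\ge2$, then $\eta$ is $m\delta$ minus the parts supported in $J'$. So it is congruent modulo $\delta$ to a sum of real roots in $L$. Any real root $\xi\in L$ with $0<\xi<\delta$ is a sum of elements of $\Sigma_L$ other than $\rho$. By (7), $(\eta,\xi)=(\rho,\xi)+\xi_k\le1$. Lemma 3.2 gives $\eta=n\delta$. Then $p(\rho)=p(\rho|_J)+n\,p(\delta)$, again a contradiction. ∎

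*Proof of B(3).* Let $\alpha=\sigma_1+\dots+\sigma_r$ be the decomposition of Lemma 7.1. A point of $\mathcal M_\alpha$ is a direct sum of stable modules. By B(2), their dimension vectors form a decomposition, which refines this one. So the direct sum morphism
$$\mathcal M_{\sigma_1}\times\dots\times\mathcal M_{\sigma_r}\to\mathcal M_\alpha$$
is surjective, and its fibres are finite. By B(2), each factor is irreducible of dimension $2p(\sigma_l)$.

Among the expressions attaining $P_L(\alpha)$, one with the most parts has all its parts in $\Sigma_L$. It therefore refines $\sum\sigma_l$, and so $P_L(\alpha)=\sum p(\sigma_l)$. ∎

## 8. Proof of Corollary C

(1) By [CB3, Theorem 2 and Proposition 2], $\mathcal C^T_{\Gamma,\lambda}$ is equivalent to the category of $\Lambda^q$-modules in which the added loops $e$ are invertible. The relation is ordered so that each such loop contributes a factor $(1+ee^*)(1+e^*e)^{-1}$. Invertibility is an open condition, inherited by submodules and quotients.

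This open set is non-empty whenever $\operatorname{Rep}(\Lambda^q,\alpha)$ is. Indeed, the factor above has determinant $1$, so it is a commutator $ABA^{-1}B^{-1}$ in $\mathrm{GL}_{\alpha_i}(\mathbb C)$. Replacing $(e,e^*)$ by $(A,B-A^{-1})$ leaves the factor unchanged.

The first assertion now follows from B(1). The second follows from B(2), since two non-empty open subsets of an irreducible variety meet.

(2) Consider a holomorphic family of modules, together with holomorphically varying non-resonant logarithms of the maps $1+aa^*$ and $1+a^*a$. Gluing in the models $d+R\,d\zeta/\zeta$ of §2 gives a holomorphic family of systems. In a family of degree zero bundles on $\mathbb P^1$, the non-trivial ones form a closed analytic subset, defined by $H^0(E(-1))\ne0$.

Near the module with all arrows zero, use principal logarithms. The bundles are trivial at that module, and hence on a neighbourhood $N$ of it.

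Let $U$ be the set of smooth points of $\operatorname{Rep}(\Lambda^1,\alpha)$ at which each polynomial $(s-1)\det(s-1-aa^*)$ has its maximal number of distinct roots. By B(2), $U$ is connected and dense, so it meets $N$.

On the universal cover $\widetilde U$, the distinct roots of each polynomial are nowhere-vanishing holomorphic functions that never coincide. One of them is the constant $1$. Continue their principal logarithms from a point over $N$. This gives a holomorphic family of non-resonant systems over the connected manifold $\widetilde U$. Its bundles are trivial at one point, and hence outside a proper analytic subset. The complement of that subset has dense image in $U$. ∎
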